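\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{microtype}
\usepackage{algorithm}
\usepackage{algpseudocode}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\E}{\mathbb E}
\newcommand{\pv}{\mathsf{PayoffVector}}
\newcommand{\sel}{\mathsf{SelectLabel}}
\newcommand{\fc}{\mathsf{Forecast}}
\newcommand{\expl}{\mathsf{Explore}}
\newcommand{\gap}{\operatorname{gap}}

\title{One Algorithm for Approximate Nash Equilibria\\
with Any Fixed Number of Players,\\
and a $5/12$ Guarantee for Three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The smallest error with which a Nash equilibrium can be approximated in
polynomial time is unknown for every number of players from two on.
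Beyond two players few techniques are available: the best guarantee has
been $1/2+\delta$ for three players, and about $1-1.587/k$ for a large
number $k$ of players. We give a single deterministic algorithm that,
for every fixed $k\ge2$ and $\delta>0$, computes a
$(c_k+\delta)$-approximate Nash equilibrium in nearly linear time, where
\[
 c_k=1-\frac2k\bigl(1-2^{-k}\bigr).
\]
Thus $c_3=5/12$ and $c_4=17/32$, and the published guarantee is improved
for every $k$. The algorithm replaces descent by a tree of no-regret
learners, whose strategies do as well as conditional expectations of the
final best responses. A fixed-point step in dimension $k$ turns the
resulting bound on average regret into a bound on the largest regret,
with arbitrarily small loss. The proof is short and needs no computer
assistance.
\end{abstract}

\section{Introduction}
\label{sec:introduction}

A \emph{Nash equilibrium} (NE) assigns a mixed strategy to each player so
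that nobody gains by deviating alone. Every finite game has
one~\cite{nash1951}, but finding one is $\mathsf{PPAD}$-complete already
for two players~\cite{daskalakis2009,chen2009}.

It is therefore natural to allow an additive error. With payoffs in
$[0,1]$, a profile is an \emph{$\epsilon$-approximate Nash equilibrium}
($\epsilon$-NE) if no deviation gains more than $\epsilon$. For a fixed
number of players and fixed $\epsilon>0$, one can be found in
quasi-polynomial time~\cite{lipton2003,babichenko2017}. Assuming the
exponential-time hypothesis for $\mathsf{PPAD}$, polynomial time is
impossible for two players when $\epsilon$ is a small
constant~\cite{rubinstein2016}, and for every constant $\epsilon<1$ once
the number of players is a large enough constant~\cite{deng2026}.
Under this hypothesis, each number of players has a positive threshold
for polynomial-time approximation. None of these thresholds is known.

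The two-player case has received the most attention. Its guarantee fell
through $3/4$, $1/2$, $0.382$ and
$0.364$~\cite{kontogiannis2009,dmpnote,dmpprogress,bbm2010} before the
descent method of Tsaknakis and Spirakis~\cite{ts2008} gave $0.3393$.
Deligkas, Fasoulakis, and Markakis~\cite{dfm2023} brought it to $1/3$.
Li and Li~\cite{lili2026} reached $0.30954$ with a computer-assisted
analysis and asked for a constant below $0.3$; a further refinement to
$0.30919$ is reported in~\cite{tang2026}. For symmetric games,
Soleymani, Jaillet, and Farina~\cite{soleymani2026} obtained
$1-1/\sqrt2$. In this history we omit arbitrarily small additive terms.

Progress for $k\ge3$ players has been much slower. Briest, Goldberg, and
R\"oglin~\cite{bgr2008} and H\'emon, de Rougemont, and
Santha~\cite{hemon2008} gave the guarantee $1-1/k$. The underlying rule
turns a guarantee $\alpha$ for $k$ players into $1/(2-\alpha)$ for $k+1$
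players, and for many years all improvements came from applying it to
better two-player algorithms. Two recent results go further. Li, Li, and
Deng~\cite{legone2026} used their LegoNE framework to find a
three-player algorithm with guarantee $1/2$, which the rule extends to
$1-1/(k-1)$. Tang, Ding, and Fang~\cite{tang2026} obtained $1-\sigma/k$
for every $\sigma<\sigma_\star\approx1.5867$ and all sufficiently large
$k$. Both build on descent.

In this paper, we go below $1/2$ for three players. The same algorithm
works for any fixed number of players, and its guarantee has a closed
form.

\begin{theorem}
\label{thm:main}
Fix $k\ge2$ and a rational $\delta\in(0,1]$, and let
\[
 c_k=1-\frac2k\bigl(1-2^{-k}\bigr).
\]
There is a deterministic algorithm that computes a $(c_k+\delta)$-NE of
any $k$-player game with rational payoffs in $[0,1]$. If the input has
length $L$ and each player has at most $n\ge2$ pure strategies, it runs
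in time $L\,(\log n)^{O(1)}$, where the implicit constants depend on $k$
and $\delta$.
\end{theorem}

The following table compares the guarantees.
\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{l|ccccc}
 \text{players}&2&3&4&5&\text{large }k\\ \hline
 \text{earlier}&\approx0.309&1/2&2/3&3/4&\approx1-1.587/k\\
 \text{Theorem~\ref{thm:main}}&1/4&5/12&17/32&49/80&1-2/k+2^{1-k}/k
\end{array}
\]
For every $k\ge3$ we have $k(1-c_k)\ge7/4$, which exceeds both
$k/(k-1)$ and $\sigma_\star$. As a by-product, the case $k=2$ gives a
constant below $0.3$. The analysis has two further consequences.

\begin{theorem}
\label{thm:variants}
Fix $k\ge2$ and a rational $\delta\in(0,1]$.
\begin{enumerate}
\item[(i)] A randomized algorithm finds a $(c_k+\delta)$-NE with
probability at least $1-1/n$ after reading only $n(\log n)^{O(1)}$
payoff entries.
\item[(ii)] In a $k$-player polymatrix game with total payoffs in
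$[0,1]$, the algorithm of Theorem~\ref{thm:main} returns a
$(1/4+\delta)$-NE.
\end{enumerate}
\end{theorem}

For polymatrix games the earlier guarantee is $1/2+\delta$, which holds
also for an unbounded number of players~\cite{dfss2017}.

Our method has two parts. First, each player's strategy is an average of
many pieces, chosen by no-regret learners at successive levels of a
tree. For the purpose of bounding regret, each piece can be replaced by
a \emph{forecast}: the average of the best responses that occur below
its node. Forecasts satisfy an exchange identity. It protects a player
whenever her piece comes from one of the two deepest levels in play,
and counting these events gives $c_k$. This bounds only an average of
regrets over the leaves of the tree, whereas we need one leaf that is
good for all players. Second, therefore, each leaf solves a small
fixed-point problem that puts all the weight on its worst-off players.
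The learners condition on these weights at finer and finer resolutions,
which preserves the exchange identity.

\paragraph{Relation to earlier techniques.}
Averaging learners that run at nested time scales is the idea behind
the swap-regret algorithms of Peng and Rubinstein~\cite{peng2024} and
Dagan, Daskalakis, Fishelson, and Golowich~\cite{dagan2024}. It has also
been used for high-dimensional calibration~\cite{peng2025,fishelson2025}.
Combining a partition of unity with Brouwer's theorem comes from the
deterministic calibration of Kakade and Foster~\cite{kakade2008}; see
also Foster and Hart~\cite{fosterhart2018}. We apply that device to $k$
weights instead of whole strategy profiles, which keeps it efficient.
Weights on the players also appear as dual variables in descent
methods~\cite{ts2008}, and the analysis in~\cite{tang2026} also counts
events in which at most one opponent uses a newer strategy. The new
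ingredients are the losses given to the learners, the exchange identity
for their forecasts, and the nested resolutions for the weights.

Our results are upper bounds, and they do not determine the threshold
for any $k$. They also require $k$ and $\delta$ to be fixed. The
exponent of $\log n$ is $O(k^2/\delta)$, and the constant factor is
exponential in a polynomial of $k/\delta$.

\section{Preliminaries}
\label{sec:preliminaries}

Write $[m]=\{1,\ldots,m\}$, $r_+=\max\{r,0\}$, and $\Delta_m$ for the
set of probability vectors in $\mathbb R^m$. Player $i\in[k]$ has
$n_i\le n$ pure strategies, and $e_a$ is the mixed strategy that plays
$a$ with probability one. A \emph{profile} is $x=(x^1,\ldots,x^k)$ with
$x^i\in\Delta_{n_i}$. Superscripts always name players. We write
$(y^i,x^{-i})$ for $x$ with its $i$th strategy replaced by $y^i$, and we
average profiles player by player.

The expected payoff $u_i(x)$ lies in $[0,1]$ and is
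\emph{multi-affine}, that is, affine in each player's strategy
separately. The game is \emph{polymatrix} if each $u_i$ is a sum of
bilinear functions of the pairs $(x^i,x^j)$, $j\ne i$. The
\emph{regret} of player $i$ and the \emph{maximum regret} are
\[
 f_i(x)=\max_{a\in[n_i]}u_i(e_a,x^{-i})-u_i(x),
 \qquad f(x)=\max_{i\in[k]}f_i(x).
\]
Thus $x$ is an $\epsilon$-NE exactly when $f(x)\le\epsilon$.

For $t\in\Delta_k$ and profiles $x,y$, define the \emph{weighted gain}
\begin{equation}
 G(t,x,y)=\sum_{i\in[k]}t_i\bigl[u_i(y^i,x^{-i})-u_i(x)\bigr].
 \label{eq:G}
\end{equation}
It lies in $[-1,1]$ and is multi-affine in $x$. If $y$ consists of best
responses to $x$, it equals $\sum_it_if_i(x)$.

Let $d(q,q')=\frac12\|q-q'\|_1$ be the total variation distance. If $F$
is a multi-affine function of a profile with values in an interval of
length $b$, then changing one player at a time gives
\begin{equation}
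 |F(x)-F(\tilde x)|\le b\sum_{j\in[k]}d(x^j,\tilde x^j).
 \label{eq:lipschitz}
\end{equation}
Each $f_i$ is a maximum of multi-affine functions with values in
$[-1,1]$, so it satisfies~\eqref{eq:lipschitz} with $b=2$.

\section{The online-learning framework}
\label{sec:framework}

We recall the one result on online learning that we use, and then
illustrate the role of forecasts with two players.

\subsection{Multiplicative weights}

A \emph{learner} on $\Delta_m$ with rate $0<\eta\le1/2$ keeps a weight
for each $a\in[m]$, initially one. In round $s$ it plays the normalized
weight vector $q_s$. It then receives $\tilde\lambda_s\in[-1,1]^m$ and
multiplies the weight of $a$ by $1-\eta\tilde\lambda_s(a)$. For every
sequence of received vectors and every $a$,
\[
 \sum_{s\in[T]}\langle\tilde\lambda_s,q_s\rangle
 \le\sum_{s\in[T]}\tilde\lambda_s(a)
   +\eta\sum_{s\in[T]}|\tilde\lambda_s(a)|+\frac{\ln m}{\eta};
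\]
see~\cite[Theorem~2.1]{ahk2012}. Suppose that $T\ge\eta^{-2}\ln m$ and
that $\tilde\lambda_s$ approximates a true loss vector $\lambda_s$, with
$\|\tilde\lambda_s-\lambda_s\|_\infty\le\eta$. It follows that
\begin{equation}
 \forall q\in\Delta_m,\qquad
 \frac1T\sum_{s\in[T]}\langle\lambda_s,q_s-q\rangle\le4\eta.
 \label{eq:mw}
\end{equation}
The losses may depend on the plays, and $q$ may be chosen in hindsight.

\subsection{An illustration with two players}
\label{sec:illustration}

This subsection is motivation and is not used in the proof. Imagine a
random profile $y$ that is revealed in $K$ stages, with conditional
expectations $\bar y_1,\ldots,\bar y_K$. Suppose that $y$ always
consists of best responses to $x=\frac1K\sum_\ell\bar y_\ell$, and put
$v(a)=\E\,u_1(y^1,\bar y_a^2)\in[0,1]$. Bilinearity and conditioning give
\[
 \E\,u_1(\bar y_a^1,\bar y_b^2)=v(\min\{a,b\}).
\]
The identity applies in both orders, so an early piece of one player is
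also paid against the later pieces of her opponent. Consequently,
\[
 \E f_1(x)=\frac1K\sum_{a\in[K]}
       \Bigl(\frac{2a-1}{K}-1\Bigr)v(a)\le\frac14.
\]

Two obstacles separate this calculation from an algorithm. It is
circular, since $x$ is built from averages of the best responses to $x$
itself. It also bounds each player's regret only in expectation, and
different outcomes might be bad for different players. The learners
remove the first obstacle, and the labels defined next remove the
second.

\section{The algorithm}
\label{sec:algorithm}

We describe the building blocks and then compose them. The parameters
are
\begin{equation}
 \begin{gathered}
 K=\Bigl\lceil\frac{6k^2}{\delta}\Bigr\rceil,\qquad
 M=\Bigl\lceil\frac{10k^3}{\delta}\Bigr\rceil,\qquad
 D=5k^2M^{K+1},\\
 \eta=\frac1{4M(M^K+1)^k},\qquad
 \rho=\frac\eta4,\qquad
 T=\frac{\lceil\log_2n\rceil}{\eta^2}.
 \end{gathered}
 \label{eq:parameters}
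\end{equation}
Only $T$ depends on the game. The algorithm accesses payoffs through one
block: $\pv(i,j,x)$ returns, for each $a\in[n_j]$, a number in $[0,1]$
within $\rho$ of $u_i(e_a,x^{-j})$. We implement it in
Section~\ref{sec:implementation}.

\subsection{Labels and tables}

A \emph{label} is a vector $t\in\Delta_k$ of weights on the players. For
each \emph{level} $\ell\in[K]$, the set of \emph{cells} is
$\mathcal C_\ell=\{0,1,\ldots,M^\ell\}^k$. The weight of cell $c$ at
label $t$ is
\[
 \varphi_{\ell,c}(t)=\prod_{i\in[k]}\bigl(1-|M^\ell t_i-c_i|\bigr)_+.
\]
A \emph{table} of level $\ell$ is a family $Z=(Z_c)_{c\in\mathcal C_\ell}$
of profiles. Its value at $t$ is
\[
 Z(t)=\sum_{c\in\mathcal C_\ell}\varphi_{\ell,c}(t)Z_c.
\]

\begin{lemma}[Interpolation]
\label{lem:tents}
Let $\ell\in[K]$ and $t,t'\in\Delta_k$.
\begin{enumerate}
\item[(a)] The weights $\varphi_{\ell,c}(t)$ are nonnegative and sum to
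one, so $Z(t)$ is a profile.
\item[(b)] If some cell $c\in\mathcal C_\ell$ has positive weight at both
$t$ and $t'$, then $\|t-t'\|_\infty\le2M^{-\ell}$.
\item[(c)] For every table $Z$ of level $\ell$ and every player $j$,
$d(Z(t)^j,Z(t')^j)\le kM^\ell\|t-t'\|_\infty$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $U_1,\ldots,U_k$ be independent and uniform on $[0,1)$. Then
$\varphi_{\ell,c}(t)$ is the probability that
$\lfloor M^\ell t_i+U_i\rfloor=c_i$ for all $i$, which proves~(a).
Positive weight requires $|M^\ell t_i-c_i|<1$ for all $i$, which
proves~(b). If $t$ and $t'$ are rounded with the same $U_i$, the
resulting cells differ with probability at most
$kM^\ell\|t-t'\|_\infty$. This proves~(c).
\end{proof}

Together, (b) and (c) say that a table barely changes within a cell of a
deeper level.

\subsection{\texorpdfstring{$\sel$}{SelectLabel}}

The input consists of tables $Z_1,\ldots,Z_K$, one of each level. They
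define a profile for every label,
\[
 x_t=\frac1K\sum_{\ell\in[K]}Z_\ell(t).
\]
We want a label that puts its weight on the players of largest regret
at $x_t$, and we search the grid
$\Lambda=\{t\in\Delta_k:Dt\in\mathbb Z^k\}$.

For each $t\in\Lambda$ and $i\in[k]$, let $\hat u_i=\pv(i,i,x_t)$. Let
$y_t^i$ be a pure strategy maximizing $\hat u_i$, and estimate the
regret by $\hat f_i(t)=\langle\hat u_i,y_t^i-x_t^i\rangle$. Choose
$t\in\Lambda$ minimizing
\[
 \widehat{\gap}(t)=\max_{i}\hat f_i(t)-\sum_it_i\hat f_i(t).
\]
The output is $(t,x,y,\hat f)$, where $x=x_t$, $y=y_t$ and
$\hat f=\max_i\hat f_i(t)$.

\begin{lemma}[The label detects the maximum regret]
\label{lem:label}
The output of $\sel$ satisfies
\[
 |\hat f-f(x)|\le2\rho,\qquad
 f(x)\le G(t,x,y)+\frac1M+8\rho.
\]
\end{lemma}
\begin{proof}
For $t\in\Delta_k$, put $\gap(t)=f(x_t)-\sum_it_if_i(x_t)$ and
\[
 r_i(t)=\Bigl(f_i(x_t)-\sum_jt_jf_j(x_t)\Bigr)_+.
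\]
The map $t\mapsto(t+r(t))/(1+\sum_jr_j(t))$ is a continuous self-map of
$\Delta_k$. By Brouwer's theorem it has a fixed point $t^*$, at which
$r_i(t^*)=t_i^*\sum_jr_j(t^*)$ for all $i$. Some player with $t_i^*>0$
has regret at most the weighted average, and hence $r_i(t^*)=0$.
Therefore $r(t^*)=0$, that is, $\gap(t^*)=0$.

Choose $t^\circ\in\Lambda$ with $\|t^\circ-t^*\|_\infty\le1/D$. By
Lemma~\ref{lem:tents}(c) and~\eqref{eq:lipschitz}, each regret changes
by at most $2k^2M^K/D$ between $x_{t^*}$ and $x_{t^\circ}$. Regrets lie
in $[0,1]$, so
\[
 \gap(t^\circ)\le\frac{4k^2M^K+k}{D}\le\frac1M.
\]

Each $\hat f_i(t)$ is within $2\rho$ of $f_i(x_t)$, and also within
$2\rho$ of $u_i(y_t^i,x_t^{-i})-u_i(x_t)$. This gives the first claim.
It also shows that the selected label has
$\widehat\gap(t)\le\widehat\gap(t^\circ)\le1/M+4\rho$. Hence
\[
 f(x)\le\hat f+2\rho
 \le\sum_it_i\hat f_i(t)+\frac1M+6\rho
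 \le G(t,x,y)+\frac1M+8\rho.\qedhere
\]
\end{proof}

\subsection{\texorpdfstring{$\fc$}{Forecast} and the learners' losses}

The algorithm traverses a tree of depth $K$ in which each internal node
has $T$ children. A \emph{node of level $\ell$} is a word
$p\in[T]^{\ell-1}$, and a \emph{leaf} is a word $\omega\in[T]^K$. We
write $\omega_{\le\ell}$ for the prefix of length $\ell$, and
$\omega\succeq p$ if $p$ is a prefix of $\omega$.

A node $p$ of level $\ell$ runs for $T$ rounds. In round $s$ it chooses
a table $Z[ps]$ of level $\ell$ and visits its child $ps$. A leaf
$\omega$ calls $\sel$ on the $K$ tables along its path and records the
output $t(\omega),x(\omega),y(\omega),\hat f(\omega)$.

After its last round, $p$ computes its \emph{forecast table}
$Y[p]=\fc(p)$, given by
\begin{equation}
 W_{p,c}=\sum_{\omega\succeq p}\varphi_{\ell,c}(t(\omega)),\qquad
 Y[p]_c=\frac1{W_{p,c}}\sum_{\omega\succeq p}
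        \varphi_{\ell,c}(t(\omega))\,y(\omega)
 \qquad(c\in\mathcal C_\ell).
 \label{eq:forecast}
\end{equation}
If $W_{p,c}=0$, we let $Y[p]_c$ be the uniform profile. Each leaf now
has a \emph{piece} and a \emph{forecast} at every level:
\[
 z_\ell(\omega)=Z[\omega_{\le\ell}]\bigl(t(\omega)\bigr),\qquad
 \bar y_\ell(\omega)=Y[\omega_{\le\ell-1}]\bigl(t(\omega)\bigr).
\]
For $0\le\ell\le K$, define the \emph{hybrid profile}
\begin{equation}
 h_\ell(\omega)=\frac1K\Bigl(\sum_{m\le\ell}z_m(\omega)
                   +\sum_{m>\ell}\bar y_m(\omega)\Bigr).
 \label{eq:hybrid}
\end{equation}
Thus $h_K(\omega)=x(\omega)$ is the profile found at the leaf, while
$h_0(\omega)$ consists of forecasts only.

A node $p$ of level $\ell$ chooses its tables with one learner on
$\Delta_{n_j}$ for each cell $c\in\mathcal C_\ell$ and player $j$. That
learner plays $Z[ps]_c^j$ in round $s$. Its true loss for
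$a\in[n_j]$ is
\begin{equation}
 \lambda_{ps,c,j}(a)=\frac1{T^{K-\ell}}\sum_{\omega\succeq ps}
   \varphi_{\ell,c}(t(\omega))\,
   G\bigl(t(\omega),(e_a,h_\ell(\omega)^{-j}),y(\omega)\bigr).
 \label{eq:loss}
\end{equation}
This definition is not circular. For $\omega\succeq ps$, the hybrid
$h_\ell(\omega)$ uses the tables currently chosen at levels up to
$\ell$, together with forecast tables of nodes in the subtree of $ps$.
All of these are known when the visit to $ps$ ends.

For each leaf in~\eqref{eq:loss}, the calls $\pv(i,j,h_\ell)$ for all
$i$ and $\pv(i,j,(y^i,h_\ell^{-i}))$ for $i\ne j$ supply all the payoffs
that occur. They give an estimate of the loss that lies in $[-1,1]$ and
has error at most $2\rho=\eta/2$. The learner receives this estimate
rounded to the nearest multiple of $\eta$. Since $1/\eta$ is an integer,
the result stays in $[-1,1]$, and its total error is at most $\eta$.

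\subsection{Complete algorithm}

Algorithm~\ref{alg:main} composes these blocks. It treats all players
alike and returns the best profile found at a leaf.

\begin{algorithm}[htbp]
\caption{The algorithm for $k$-player games}
\label{alg:main}
\begin{algorithmic}[1]
 \Require A $k$-player game and the parameters~\eqref{eq:parameters}.
 \State $\expl(\text{empty word})$
 \State \Return $x_{\mathrm{out}}=x(\omega)$ for a leaf $\omega$
        minimizing $\hat f(\omega)$
 \Statex
 \Procedure{$\expl$}{$p$}
  \If{$p$ has length $K$}
   \State $(t(p),x(p),y(p),\hat f(p))
           =\sel(Z[p_{\le1}],\ldots,Z[p_{\le K}])$
  \Else
   \State let $\ell$ be the level of $p$
   \State start a new learner of rate $\eta$ for each
          $(c,j)\in\mathcal C_\ell\times[k]$
   \For{$s=1,\ldots,T$}
    \State for all $(c,j)$, let $Z[ps]_c^j$ be the current play of
           learner $(c,j)$
    \State $\expl(ps)$
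    \State give each learner $(c,j)$ the rounded estimate of
           $\lambda_{ps,c,j}$
   \EndFor
   \State $Y[p]=\fc(p)$
  \EndIf
 \EndProcedure
\end{algorithmic}
\end{algorithm}

\section{Approximation analysis}
\label{sec:analysis}

Fix an execution. Throughout this section, $\E$ denotes the average over
a uniformly random leaf $\omega$, and we suppress the argument $\omega$
where possible. The proof follows the chain
\[
 f(x_{\mathrm{out}})\ \lesssim\ \E\,G(t,h_K,y)
 \ \lesssim\ \E\,G(t,h_0,y)\ \lesssim\ c_k,
\]
where $\lesssim$ hides terms that vanish as $K$ and $M$ grow. The label
$t$ and the responses $y$ stay fixed along the chain. In particular, we
never claim that $y$ is a best response to $h_0$.

\subsection{Properties needed for the bound}

The building blocks enter the proof through two inequalities.

\begin{lemma}[Properties of an execution]
\label{lem:properties}
We have
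\begin{equation}
 f(x_{\mathrm{out}})\le\E\,G(t,h_K,y)+\frac2M,
 \label{eq:output}
\end{equation}
and, for every level $\ell$ and player $j$,
\begin{equation}
 \E\Bigl[G\bigl(t,(z_\ell^j,h_\ell^{-j}),y\bigr)
        -G\bigl(t,(\bar y_\ell^j,h_\ell^{-j}),y\bigr)\Bigr]\le\frac1M.
 \label{eq:learners}
\end{equation}
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:label} and the choice of the output, every leaf
satisfies
\[
 f(x_{\mathrm{out}})\le f(x)+4\rho\le G(t,h_K,y)+\frac1M+12\rho.
\]
Since $12\rho=3\eta\le1/M$, averaging gives~\eqref{eq:output}.

Fix a node $p$ of level $\ell$. Apply~\eqref{eq:mw} to its learner
$(c,j)$ with $q=Y[p]_c^j$. As $G$ is affine in the strategy of player
$j$, this says that the average over $\omega\succeq p$ of
\[
 \varphi_{\ell,c}(t)\Bigl[
   G\bigl(t,(Z[\omega_{\le\ell}]_c^j,h_\ell^{-j}),y\bigr)
  -G\bigl(t,(Y[p]_c^j,h_\ell^{-j}),y\bigr)\Bigr]
\]
is at most $4\eta$. Sum over $c\in\mathcal C_\ell$. By affinity again,
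the two terms become those in~\eqref{eq:learners}, and the bound becomes
$4\eta|\mathcal C_\ell|\le1/M$. Finally, average over $p$.
\end{proof}

\subsection{From the output to the forecasts}

Each piece has weight only $1/K$. Replacing the pieces of one level by
forecasts is therefore a first-order change, which the learners control.

\begin{proposition}[Replacing pieces by forecasts]
\label{prop:hybrid}
\[
 \E\,G(t,h_K,y)\le\E\,G(t,h_0,y)+\frac kM+\frac{2k^2}K.
\]
\end{proposition}
\begin{proof}
Fix a leaf and a level $\ell$, and abbreviate $G(t,\cdot,y)$ to
$G(\cdot)$. By~\eqref{eq:hybrid},
\[
 h_\ell^j-h_{\ell-1}^j=\frac1K\bigl(z_\ell^j-\bar y_\ell^j\bigr),
 \qquad d(h_\ell^j,h_{\ell-1}^j)\le\frac1K.
\]
For $j\in[k+1]$, let $g_j$ be the profile that follows $h_{\ell-1}$ for
the players before $j$ and $h_\ell$ for the others. Thus $g_1=h_\ell$
and $g_{k+1}=h_{\ell-1}$. For $j\in[k]$, affinity
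and~\eqref{eq:lipschitz} with $b=2$ give
\[
 \begin{aligned}
 G(g_j)-G(g_{j+1})
 &=\frac1K\bigl[G(z_\ell^j,g_j^{-j})-G(\bar y_\ell^j,g_j^{-j})\bigr]\\
 &\le\frac1K\bigl[G(z_\ell^j,h_\ell^{-j})
              -G(\bar y_\ell^j,h_\ell^{-j})\bigr]+\frac{4(j-1)}{K^2}.
 \end{aligned}
\]
Sum over $j$, average over the leaves, and use~\eqref{eq:learners}:
\[
 \E\,G(t,h_\ell,y)-\E\,G(t,h_{\ell-1},y)\le\frac k{KM}+\frac{2k^2}{K^2}.
\]
Summing over $\ell\in[K]$ completes the proof.
\end{proof}

\subsection{Exchanging forecasts and responses}

The next lemma replaces the conditioning used in
Section~\ref{sec:illustration}. It holds with the factor $t_i$ inside
the expectation, even though the label was chosen after all the tables
were known. This is the purpose of the nested resolutions. Put
\[
 \kappa=\frac{2k^2}M.
\]
In the statement, each argument of $u_i$ is assigned to the player named
by its superscript.

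\begin{lemma}[Exchange]
\label{lem:exchange}
Let $i\in[k]$, $\ell\in[K]$ and $S\subseteq[k]$. For each $j\notin S$,
fix a level $m_j<\ell$, and let $B=(\bar y_{m_j}^j)_{j\notin S}$.
\begin{enumerate}
\item[(a)] If $S=\{q\}$, then
\[
 \bigl|\E[t_i\,u_i(\bar y_\ell^q,B)]-\E[t_i\,u_i(y^q,B)]\bigr|\le\kappa.
\]
\item[(b)] If $S=\{q,r\}$ with $q\ne r$, then
\[
 \bigl|\E[t_i\,u_i(\bar y_\ell^q,y^r,B)]
       -\E[t_i\,u_i(y^q,\bar y_\ell^r,B)]\bigr|\le\kappa.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
We construct a random pair of leaves. Draw $\omega$ uniformly and let
$p=\omega_{\le\ell-1}$. Draw $c\in\mathcal C_\ell$ with probability
$\varphi_{\ell,c}(t(\omega))$. Then draw $\omega'\succeq p$ with
probability $\varphi_{\ell,c}(t(\omega'))/W_{p,c}$. A pair of leaves
below the same node $p$ has probability
\[
 \frac1{T^K}\sum_{c:\,W_{p,c}>0}
 \frac{\varphi_{\ell,c}(t(\omega))\,\varphi_{\ell,c}(t(\omega'))}{W_{p,c}},
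\]
and all other pairs have probability zero. The law of
$(\omega,\omega')$ is therefore symmetric. By~\eqref{eq:forecast},
\begin{equation}
 \E[y(\omega')\mid\omega]=\bar y_\ell(\omega).
 \label{eq:conditional}
\end{equation}

Write primes for quantities evaluated at $\omega'$.
Lemma~\ref{lem:tents}(b) gives $\|t-t'\|_\infty\le2M^{-\ell}\le2/M$. For
$m<\ell$, the two leaves share their forecast table of level $m$. By
Lemma~\ref{lem:tents}(c), their forecasts at that level are at distance
at most $2kM^{m-\ell}\le2k/M$ for each player. Thus, by
\eqref{eq:lipschitz}, for any strategies $A$ of the players in $S$,
\begin{equation}
 |t_i'\,u_i(A,B')-t_i\,u_i(A,B)|\le\frac2M+(k-1)\frac{2k}M\le\kappa.
 \label{eq:stable}
\end{equation}

For~(a), use~\eqref{eq:conditional} and then symmetry:
\[
 \E[t_i\,u_i(\bar y_\ell^q,B)]
 =\E[t_i\,u_i(y'^q,B)]=\E[t_i'\,u_i(y^q,B')].
\]
By~\eqref{eq:stable}, the last expression is within $\kappa$ of
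$\E[t_i\,u_i(y^q,B)]$. For~(b), the same steps give
\[
 \E[t_i\,u_i(\bar y_\ell^q,y^r,B)]
 =\E[t_i\,u_i(y'^q,y^r,B)]=\E[t_i'\,u_i(y^q,y'^r,B')].
\]
By~\eqref{eq:stable}, this is within $\kappa$ of
$\E[t_i\,u_i(y^q,y'^r,B)]$, which equals
$\E[t_i\,u_i(y^q,\bar y_\ell^r,B)]$ by~\eqref{eq:conditional}.
\end{proof}

\subsection{Evaluating the guarantee}

The constant $c_k$ has the following interpretation. If $U$ is the
maximum of $k-1$ independent uniform variables on $[0,1]$, then
\begin{equation}
 \E(2U-1)_+=\int_{1/2}^1(2s-1)(k-1)s^{k-2}\,ds
 =1-2\int_{1/2}^1s^{k-1}\,ds=c_k.
 \label{eq:constant}
\end{equation}

\begin{proposition}[The gain against the forecasts]
\label{prop:forecast}
\[
 \E\,G(t,h_0,y)\le c_k+\frac{k^2}K+\frac{4k^3}M.
\]
\end{proposition}
\begin{proof}
Fix a player $i$ and put $\theta_i=\E\,t_i$. For a tuple
$m=(m_j)_{j\ne i}\in[K]^{k-1}$ of levels for the opponents, and a tuple
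$l=(l_j)_{j\in[k]}\in[K]^k$ of levels for all players, define
\[
 v(m)=\E\bigl[t_i\,u_i\bigl(y^i,(\bar y_{m_j}^j)_{j\ne i}\bigr)\bigr],
 \qquad
 w(l)=\E\bigl[t_i\,u_i\bigl((\bar y_{l_j}^j)_{j\in[k]}\bigr)\bigr].
\]
Both lie in $[0,\theta_i]$. Expanding $h_0$ by multi-affinity, the
contribution of player $i$ to $\E\,G(t,h_0,y)$ is
\begin{equation}
 \Gamma_i=\frac1{K^{k-1}}\sum_mv(m)-\frac1{K^k}\sum_lw(l).
 \label{eq:expansion}
\end{equation}

Write $a(m)=\max_jm_j$, and call $m$ \emph{regular} if only one opponent
attains this maximum. Let $m$ be regular, with maximum $a$ attained by
$q$. For each $b\in\{a+1,\ldots,K\}$ we find two tuples $l$ for which
$w(l)$ nearly covers $v(m)$.

\emph{Player $i$ is deepest.} Take $l_i=b$ and $l_j=m_j$ for $j\ne i$.
Lemma~\ref{lem:exchange}(a) at level $b$ replaces $\bar y_b^i$ by $y^i$.
Hence $w(l)\ge v(m)-\kappa$.

\emph{Player $i$ is second deepest.} Take $l_q=b$, $l_i=a$ and $l_j=m_j$
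for the other players. Lemma~\ref{lem:exchange}(a) at level $b$ replaces
$\bar y_b^q$ by $y^q$. All players other than $i$ and $q$ have levels
below $a$. Therefore Lemma~\ref{lem:exchange}(b) at level $a$ replaces
$(\bar y_a^i,y^q)$ by $(y^i,\bar y_a^q)$. Hence $w(l)\ge v(m)-2\kappa$.

Each tuple $l$ constructed in this way has a unique largest entry. Its
position tells us which case applies, and $l$ then determines $m$ and
$b$. No tuple is therefore used twice. The unused terms are nonnegative,
so
\[
 \frac1{K^k}\sum_lw(l)
 \ge\frac1{K^{k-1}}\sum_{m\text{ regular}}\frac{2(K-a(m))}K\,v(m)-2\kappa.
\]
Substitute this into~\eqref{eq:expansion} and use
$0\le v(m)\le\theta_i$. With $m$ uniform on $[K]^{k-1}$, we obtain
\[
 \Gamma_i\le\theta_i\left(
   \E_m\Bigl(\frac{2a(m)}K-1\Bigr)_++\Pr_m[m\text{ is not regular}]
   \right)+2\kappa.
\]
The probability is at most $\binom{k-1}2/K\le k^2/(2K)$. For the
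expectation, generate $m_j=\lceil KU_j\rceil$ from independent uniform
$U_j\in(0,1]$. Then $a(m)/K\le\max_jU_j+1/K$, so by~\eqref{eq:constant}
the expectation is at most $c_k+2/K\le c_k+k^2/(2K)$. Summing over $i$,
with $\sum_i\theta_i=1$ and $2k\kappa=4k^3/M$, proves the claim.
\end{proof}

Combining~\eqref{eq:output} with Propositions~\ref{prop:hybrid}
and~\ref{prop:forecast} gives
\begin{equation}
 f(x_{\mathrm{out}})\le c_k+\frac{3k^2}K+\frac{2+k+4k^3}M
 \le c_k+\frac{3k^2}K+\frac{5k^3}M\le c_k+\delta.
 \label{eq:final}
\end{equation}
This is the guarantee in Theorem~\ref{thm:main}.

\begin{proof}[Proof of Theorem~\ref{thm:variants}(ii)]
In a polymatrix game, $u_i$ is affine in $x^{-i}$ jointly, so the
opponents of $i$ can be treated as one player. The proof of
Lemma~\ref{lem:exchange} applies with this block in the role of $q$ or
$r$, because joint affinity is all that is needed to
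use~\eqref{eq:conditional}. For $a,b\in[K]$, put
\[
 v(a)=\E[t_i\,u_i(y^i,\bar y_a^{-i})],\qquad
 w(a,b)=\E[t_i\,u_i(\bar y_a^i,\bar y_b^{-i})].
\]
Then $\Gamma_i=K^{-1}\sum_av(a)-K^{-2}\sum_{a,b}w(a,b)$. For $b>a$, the
two cases above give $w(b,a)\ge v(a)-\kappa$ and
$w(a,b)\ge v(a)-2\kappa$. It follows that
\[
 \Gamma_i\le\frac{\theta_i}K\sum_{a\in[K]}\Bigl(\frac{2a}K-1\Bigr)_++2\kappa
 \le\theta_i\Bigl(\frac14+\frac2K\Bigr)+2\kappa.
\]
So Proposition~\ref{prop:forecast}, and with it~\eqref{eq:final}, holds
with $1/4$ in place of $c_k$.
\end{proof}

\subsection{Implementing the payoff evaluations}
\label{sec:implementation}

It remains to bound the resources. Constants in this subsection depend
on $k$ and $\delta$. The tree has $T^K=O((\log n)^K)$ leaves. Each leaf
accounts for $k|\Lambda|$ calls to $\pv$ in $\sel$, and at most $2k^2K$
calls for the losses. Hence there are $O((\log n)^K)$ calls in total.

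All numbers stay short. A learner's weights are products of at most $T$
factors, each a multiple of $\eta^2$ in $[0,2]$. Its play therefore has
a common denominator of $O(\log n)$ bits. Labels lie in $\Lambda$, so
the values $\varphi_{\ell,c}(t)$ have a constant common denominator.
By~\eqref{eq:forecast}, each strategy in a forecast table has a common
denominator of $O(\log n)$ bits as well. Every strategy passed to $\pv$
is a combination of constantly many such strategies, with coefficients
of constant length.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Round every payoff once to a multiple of $\rho$ in $[0,1]$, with error
at most $\rho$. Answer each call to $\pv$ by exact evaluation in the
rounded game. This meets the specification and takes one pass over a
payoff table, using numbers of $O(\log n)$ bits. The remaining work
consists of $n(\log n)^{O(K)}$ arithmetic operations on numbers of
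$(\log n)^{O(K)}$ bits. We may take $n$ to be the larger of $2$ and
$\max_in_i$, so the total time is $L(\log n)^{O(K)}$. The guarantee
is~\eqref{eq:final}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:variants}(i)]
The calls to $\pv$ request at most $Q=O(n(\log n)^K)$ numbers. Each is
the mean of a $[0,1]$-valued variable that can be sampled by reading one
payoff entry. Answer with the average of
$\lceil\ln(2Qn)/(2\rho^2)\rceil$ fresh samples. By Hoeffding's
inequality~\cite{hoeffding1963}, conditionally on the past, an answer
has error above $\rho$ with probability at most $1/(Qn)$. With
probability at least $1-1/n$, all answers meet the specification. The
proof of~\eqref{eq:final} holds for every such execution.
\end{proof}

\section{Discussion}
\label{sec:discussion}

The analysis separates two difficulties of approximating equilibria with
several players. One is that all players must be satisfied at the same
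profile. For a fixed number of players, the labels handle this at an
arbitrarily small cost in the guarantee. The other is that a strategy
must be chosen before the responses to it are known. The learners and
the exchange lemma handle this in part, and the constant $c_k$ measures
what remains.

The exchange stops at the second-deepest player for a specific reason.
When two opponents use deeper forecasts than player $i$, their pieces
share information that hers lacks, and averaging does not remove their
correlation. Proposition~\ref{prop:forecast} bounds all such terms below
by zero. They make up about a $1-2/k$ fraction of the expansion, and
$c_k$ exceeds this fraction by only $2^{1-k}/k$.

The main question left open is whether polynomial time allows a
guarantee of $1-\omega(1/k)$, or a guarantee below $1/3$ for three
players. Either would require control of the terms that we discard. It
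would also be useful to reach $c_k+\delta$ in time polynomial in
$1/\delta$, and to extend the bound $1/4$ to polymatrix games with an
unbounded number of players, where exhaustive search for a label is no
longer possible.

\end{document}
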